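\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Observability for parabolic equations from space-time sets\\
of parabolic dimension larger than $n+1$ and its applications}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove an observability estimate for parabolic equations in $\Omega\times(0,T)$, where $\Omega\subset\R^n$ is convex or of class $C^1$. The leading coefficients are Lipschitz, the lower order coefficients are merely measurable, and all of them depend on space and time. The observation may be taken over any set of positive measure and, more generally, with respect to any Frostman measure of parabolic dimension larger than $n+1$. This threshold is sharp. We also obtain a H\"older estimate at one point in time from sets of dimension larger than $n-1$. As a consequence, norm and time optimal controls are pointwise bang-bang.
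\end{abstract}

\section{Introduction and main result}

Throughout, $T>0$ and $\Omega\subset\R^n$, $n\ge1$, is a bounded connected open set which is either convex or of class $C^1$. The equation under study is
\begin{equation}\label{eq}
\left\{\begin{array}{ll}
\partial_tu-\dv(A\nabla u)+b\cdot\nabla u+au=0&\text{in }\Omega\times(0,T),\\
u=0&\text{on }\partial\Omega\times(0,T),\\
u(\cdot,0)\in L^2(\Omega).&
\end{array}\right.
\end{equation}
All functions are real valued. The matrix $A$ is symmetric and Lipschitz on $\R^n\times[0,T]$, with $\lambda^{-2}I\le A\le\lambda^2I$ for some $\lambda\ge1$. We assume $b\in L^\infty(\Omega\times(0,T))^n$ and $a\in L^\infty(0,T;L^q(\Omega))$, where $q>n$ and $q\ge2$. By the \emph{data} we mean $\Omega$, $T$, $q$, $\lambda$, the Lipschitz constant of $A$ and the norms of $a$ and $b$. Constants may always depend on the data. Write $\|u(t)\|$ for the norm of $u(\cdot,t)$ in $L^2(\Omega)$. Solutions are continuous in $\Omega\times(0,T]$ and satisfy
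\begin{equation}\label{energy}
\|u(t_2)\|\le e^{C_0(t_2-t_1)}\|u(t_1)\|,\qquad 0\le t_1\le t_2\le T.
\end{equation}
We ask \emph{for which measures $\mu$ on $\Omega\times(0,T)$ all solutions satisfy}
\begin{equation}\label{obs}
\|u(T)\|\le C\int|u|\,d\mu .
\end{equation}

When $\mu$ is Lebesgue measure on $\omega\times E$ with $\omega$ open, the case $E=(0,T)$ is classical (see \cite{FI}). Phung and Wang \cite{PW} proved \eqref{obs} for every $E$ of positive measure, with $A=I$, $\Omega$ convex, and $a,b$ as above. For $C^2$ domains, see \cite{PWZ}.

When $\mu$ is Lebesgue measure on an arbitrary set $D$ of positive measure, \eqref{obs} was obtained for the heat equation in \cite{AEWZ} and for analytic coefficients in \cite{EMZ}. Bounded potentials $a(x,t)$, with $A=I$ and $b=0$, were recently treated by Zhu \cite{Z} for $n=1$, and by Wang and Zhang \cite{WZ} in $C^2$ domains of any dimension. The latter work is the closest to ours. It rests on the estimate
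\begin{equation}\label{wz}
\|u(t_2)\|\le e^{CN^{3/2}}\|u(t_2)\|_{L^2(\omega)},\qquad
N\approx1+\frac1{t_2-t_1}+\log^+\frac{\|u(t_1)\|}{\|u(t_2)\|},
\end{equation}
for sets $\omega\subset\Omega$ of positive measure.

When the observation set is Lebesgue null, the results known to us concern time-independent coefficients and sets of product form. Burq and Moyano \cite{BM} allow Lipschitz coefficients and spatial sets of dimension close to $n$. For the heat equation, any spatial dimension larger than $n-1$ suffices \cite{GLMO}; see \cite{HWW} for finer gauges.

Our main result needs no analyticity, no autonomy and no product structure.

\begin{thm}\label{T1}
Let $0<\delta\le1$ and $\Gamma>0$. Let $\mu$ be a nonzero Borel measure on $\Omega\times(0,T)$ such that
\begin{equation}\label{frost}
\mu\big(B(x,r)\times[t-r^2,t]\big)\le\Gamma r^{n+1+\delta}\qquad\text{for all }x,\ t\text{ and }r>0.
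\end{equation}
Then \eqref{obs} holds, with $C$ depending only on $\mu$ and the data. In particular,
\begin{equation}\label{obsD}
\|u(T)\|\le C\int_D|u(x,t)|\,dxdt
\end{equation}
for every measurable $D\subset\Omega\times(0,T)$ with $|D|>0$. Here $C$ depends on $D$ only through a lower bound for $|D|$.
\end{thm}

The second result replaces $N^{3/2}$ by $N$ in \eqref{wz}. It thus extends the H\"older estimate of \cite{PW} from balls to sets of dimension larger than $n-1$.

\begin{thm}\label{T2}
Let $0<\delta\le1$, and let $\sigma$ be a nonzero Borel measure on $\Omega$ with $\sigma(B(x,r))\le\Gamma r^{n-1+\delta}$ for all balls.

{\rm(i)} There are $C>0$ and $\theta\in(0,1)$ such that, for $0\le t_1<t_2\le T$,
\begin{equation}\label{holder}
\|u(t_2)\|\le e^{C\left(1+\frac1{t_2-t_1}\right)}\Big(\int|u(x,t_2)|\,d\sigma\Big)^{\theta}\|u(t_1)\|^{1-\theta}.
\end{equation}

{\rm(ii)} For $0<t\le T$, one has $\|u(t)\|\le e^{C(1+1/t)}\int_0^t\int|u(x,s)|\,d\sigma ds$.

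{\rm(iii)} Let $0<\beta\le1$, and let $m$ be a nonzero Borel measure on $(0,T)$ with $m(I)\le\Gamma|I|^\beta$ for all intervals $I$. Then \eqref{obs} holds for $\mu=\sigma\otimes m$.
\end{thm}

\begin{rem}
(a) Equip $\R^{n+1}$ with the metric $|x-x'|+|t-t'|^{1/2}$, for which it has dimension $n+2$. By Frostman's lemma \cite[Theorem 8.17]{Ma}, every compact $D\subset\Omega\times(0,T)$ of Hausdorff dimension larger than $n+1$ carries a measure as in Theorem \ref{T1}. Hence $\|u(T)\|\le C\sup_D|u|$. By Theorem \ref{T2}(iii), the same holds for $D=\omega\times E$ if $\omega$ and $E$ are compact with Euclidean dimensions $\dim\omega>n-1$ and $\dim E>0$.

(b) Both theorems fail for $\delta=0$. Take the heat equation in a ball centred at $0$, and a solution which is odd in $x_1$. It vanishes on the support of $\sigma\otimes dt$, where $\sigma$ is surface measure on $\{x_1=0\}$.

(c) For $n\ge3$, Lipschitz continuity of $A$ cannot be weakened to H\"older continuity. Indeed, Filonov \cite{Fi} constructed a compactly supported eigenfunction for a matrix $A(x)$ which is H\"older of every order less than one.

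(d) We do not treat general Lipschitz domains. The only property of $\partial\Omega$ that we use is (G) in Subsection 2.1.
\end{rem}

The proof follows the scheme
\begin{align*}
&\text{convexity for limits of }N^{-1}\log|u|\text{ as }N\to\infty\\
&\qquad\Longrightarrow\text{ lower bounds for }|u|\text{ near one time, off a small set}\\
&\qquad\Longrightarrow\text{ observability.}
\end{align*}
The convexity is a limiting form of the frequency monotonicity in \cite{P}, \cite{EFV}. The limits are taken as in the theory of viscosity solutions \cite{BP}, and this is what lets us handle a variable matrix $A$ and a rough boundary. The induction on scales is modelled on the elliptic theorem of Logunov and Malinnikova \cite{LM}. Lemma \ref{count} is a parabolic substitute for Logunov's simplex lemma \cite{Lo}, combined with the counting argument of Cheeger and Naber \cite{CN}. For nodal sets of parabolic equations, see \cite{HJ}, \cite{HKM}. The use of local star-shapedness goes back, in this subject, to \cite{AEWZ}. The last implication is a logarithmic variant of the telescoping method of \cite{M}, \cite{PW}. As in \cite{WZ}, we choose the time intervals by their measure and allow a loss which is superlinear in $N$.

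Section 2 contains the proofs of Theorems \ref{T1} and \ref{T2}. Section 3 deals with bang-bang controls. Three auxiliary results are proved in the Appendix.

\section{Proof of Theorems \ref{T1} and \ref{T2}}

\subsection{Preliminary results}

We use the classical local estimates for weak solutions \cite[Chapter III]{LSU}. Extend $u$ by zero outside $\Omega$, and put $P_r=B(x,r)\times(t-r^2,t]$, where $r\le1$ and $r^2\le t$. Then
\begin{equation}\label{loc}
r^{(n+2)/2}\sup_{P_{r/2}}|u|+r\|\nabla u\|_{L^2(P_{r/2})}\le C\|u\|_{L^2(P_r)}.
\end{equation}
With zero Dirichlet data, this requires no regularity of the boundary. In the interior, bounded solutions satisfy uniform H\"older estimates up to the final time.

The domain has the following property, which is checked in the Appendix.

\medskip
\noindent(G) \emph{For each $L\ge1$ there is $\kappa\in(0,1)$ such that, for all small $r$ and all $x_1\in\Omega$, there is $x\in B(x_1,r)$ for which $\Omega\cap B(x,Lr)$ is star-shaped with respect to every point of $B(x,\kappa r)$.}
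\medskip

Both theorems follow from the next two propositions. The first is proved in Subsection 2.3 and the second in the Appendix.

\begin{prop}\label{P1}
Let $K\subset\Omega$ be compact, $n-1<d\le n$ and $0<\gamma\le(d-n+1)/4$. There are $p,C\ge1$ with the following property. Let $u$ solve \eqref{eq}, let $0\le t_1<t_2\le T$, and suppose that
\[
u(t_2)\ne0,\qquad N\ge1+\frac1{t_2-t_1},\qquad\|u(t_1)\|\le e^N\|u(t_2)\|.
\]

{\rm(i)} If $\sigma$ is a probability measure on $K$ with $\sigma(B(x,r))\le\Gamma r^d$ for all balls, then
\[
\int|u(x,t_2)|\,d\sigma\ge e^{-C'N}\|u(t_2)\|,
\]
where $C'$ depends on the same quantities as $C$ and on $\Gamma$.

{\rm(ii)} For each $0<\rho\le1$ there is a union $X$ of at most $CN^p\rho^{-d}$ balls of radius $\rho$ such that
\[
|u(x,t)|\ge\exp\big(-CN\rho^{-\gamma/p}\big)\|u(t_2)\|\qquad\text{for }x\in K\setminus X,\quad0\le t_2-t\le\rho^2/C.
\]
\end{prop}

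\begin{prop}\label{P2}
Let $F$ be continuous and nonincreasing on $[0,T]$, with $F(T)=0$. Let $m$ be a probability measure on $(0,T)$ with $m(I)\le\Gamma|I|^\beta$ for all intervals, where $0<\beta\le1$. Let $1\le\alpha<1+\beta$ and $J\in[-\infty,\infty)$. Suppose that
\begin{equation}\label{hyp}
\min_GF\le J+C_1N^\alpha
\end{equation}
whenever $N\ge1$ and $G\subset[1/N,T]$ is a compact set such that
\begin{equation}\label{goodG}
m(G)\ge1/N\qquad\text{and}\qquad F(t-1/N)-F(t)\le N\quad\text{for all }t\in G.
\end{equation}
Then $J\ge-C$, where $C$ depends only on $\Gamma,\beta,\alpha,C_1$.
\end{prop}

\subsection{Proof of the theorems}

\textbf{Proof of Theorem \ref{T1}.} Restrict $\mu$ to $K\times(0,T)$, where $K\subset\Omega$ is compact and this set has positive measure. Normalize the restriction to be a probability measure, and let $m$ be its time marginal. Covering $K$ by balls of radius $|I|^{1/2}$, we see from \eqref{frost} that $m(I)\le C|I|^{1/2}$. We may assume that $\|u(T)\|=1$ and that $\int|u|\,d\mu$ is finite. Put
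\[
F(t)=\log\|u(t)\|+C_0(T-t),\qquad J=\log\int|u|\,d\mu .
\]
By \eqref{energy}, $F$ is finite, continuous and nonincreasing. We verify \eqref{hyp} with $\alpha=5/4$.

Let $N$ and $G$ satisfy \eqref{goodG}. For each $t\in G$, Proposition \ref{P1} applies on $[t-1/N,t]$ with $2N$ in place of $N$. We use it with
\[
d=n-1+\delta/2,\qquad\gamma=\delta/16,\qquad\rho=cN^{-4p/\delta},
\]
where $c$ is small. Cover $G$ by at most $C\rho^{-2}$ intervals $I_i=[t^i-\rho^2/C,t^i]$ with $t^i\in G$. Let $X_i$ be the set given by (ii) at time $t^i$. By \eqref{frost},
\[
\mu\Big(\bigcup_iX_i\times I_i\Big)\le C\rho^{-2}N^p\rho^{-d}\rho^{n+1+\delta}=Cc^{\delta/2}N^{-p}\le\frac1{2N}.
\]
The rest of $K\times G$ has measure at least $1/(2N)$. Since $\rho^{-\gamma/p}\le CN^{1/4}$, on that set we have $\log|u|\ge\min_GF-CN^{5/4}$. This gives \eqref{hyp}. Proposition \ref{P2} with $\beta=1/2$ now yields $J\ge-C$, which is \eqref{obs}.

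For \eqref{obsD}, take $d\mu=1_D\,dxdt$ and $\delta=1$, and choose $K$ with $T|\Omega\setminus K|\le|D|/2$. \qed

\medskip
\noindent\textbf{Proof of Theorem \ref{T2}.} As before, we may assume that $\sigma$ is a probability measure on a compact $K\subset\Omega$. Apply Proposition \ref{P1}(i) with $d=n-1+\delta$, $\gamma=\delta/4$ and
\[
N=1+\frac1{t_2-t_1}+C_0T+\log\frac{\|u(t_1)\|}{\|u(t_2)\|}.
\]
Rearranging gives \eqref{holder} with $\theta=1/(1+C')$.

For (ii), assume $u(t)\ne0$ and denote the double integral by $I$. Fix $z\in(0,1)$ with $z^2>1-\theta$, and put $s_k=tz^k$. At some $s\in(s_{k+1},s_k)$ we have $\int|u(x,s)|\,d\sigma\le I/(s_k-s_{k+1})$. Using \eqref{holder} on $[s_{k+2},s]$ and \eqref{energy}, we get
\[
\log\|u(s_k)\|\le\theta\log I+(1-\theta)\log\|u(s_{k+2})\|+C(1+z^{-k}/t).
\]
Multiply by $(1-\theta)^{k/2}$ and sum over even $k$. This gives $\log\|u(t)\|\le\log I+C(1+1/t)$.

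For (iii), normalize $m$ and $u$, and define $F$ and $J$ as in the previous proof. If $G$ and $N$ satisfy \eqref{goodG}, Proposition \ref{P1}(i) gives $\int|u|\,d\mu\ge N^{-1}\exp(\min_GF-CN)$. Thus Proposition \ref{P2} applies with $\alpha=1$. \qed

\subsection{Proof of Proposition \ref{P1}}

We first work locally, with final time $0$. Write $B_r=B(0,r)$ and
\[
Q(x,r,N)=B(x,r)\times(-r^2/N,0],\qquad M(x,r,N)=\sup_{Q(x,r,N)}|u|.
\]
An \emph{$\eps$-solution} in $Q(0,10,N)$ is a bounded weak solution of the equation in \eqref{eq} whose coefficients satisfy, on this cylinder,
\[
\|A-I\|_{\infty}+\operatorname{Lip}(A)+\|b\|_\infty+\|a\|_{L^\infty_tL^q_x}\le\eps .
\]
We also need \emph{$\eps$-solutions with boundary}. In that case the equation holds only for $x\in U$, where $U\subset B_{10}$ is open and star-shaped with respect to every point of a ball $B_\kappa$. The function $u$ has zero Dirichlet data on $\partial U\cap B_{10}$ and is extended by zero.

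A triple $(x,r,N)$ is called \emph{admissible} if $u$ is defined on $Q(x,10r,N)$ and
\[
0<M(x,10r,N)\le e^NM(x,r,N).
\]
If $u$ is an $\eps$-solution on $Q(x,10r,N)$ and $r\le1$, then $u(x+ry,r^2t)$ is an $\eps$-solution on $Q(0,10,N)$. This rescaling turns $(x,r,N)$ into $(0,1,N)$.

\medskip
\emph{The first step is to describe the limit $N\to\infty$.} Let $u_k$ be $\eps_k$-solutions in $Q(0,10,N_k)$, where $\eps_k\to0$ and $N_k\to\infty$. Suppose that $(0,1,N_k)$ is admissible for $u_k$, and normalize so that $M(0,10,N_k)=1$. We allow two cases. Either there is no boundary, and we put $\Sigma=\overline B_1$. Or the $u_k$ are solutions with boundary, with the same $\kappa$, and we put $\Sigma=\{0\}$. Set
\[
h_k=1/N_k,\qquad v_k(y,s)=u_k(y,h_ks),\qquad(y,s)\in\mathcal Q=B_{10}\times(-100,0].
\]
Pass to a subsequence along which $h_k\log\sup_O|v_k|$ converges in $[-\infty,0]$ for each $O$ in a countable base of the topology of $\mathcal Q$. Let $\varphi(z)$ be the infimum of these limits over all $O\ni z$. We call $\varphi$ a \emph{profile}. It is upper semicontinuous and nonpositive. For compact $E\subset\mathcal Q$ and relatively open $O\subset\mathcal Q$,
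\begin{equation}\label{relax}
\limsup_kh_k\log\sup_E|v_k|\le\max_E\varphi,\qquad
\liminf_kh_k\log\sup_O|v_k|\ge\sup_O\varphi .
\end{equation}
In particular, admissibility gives
\begin{equation}\label{nontriv}
\max_{\overline B_1\times[-1,0]}\varphi\ge-1 .
\end{equation}
The equation enters through the next lemma, which is proved in the Appendix.

\begin{lem}\label{visc}
Let $\varphi$ be a profile and $\phi$ a smooth function. Suppose that $\varphi-\phi$ has a finite local maximum, relative to $\mathcal Q$, at $z_0=(y_0,s_0)$.

{\rm(i)} At $z_0$ one has $\partial_s\phi\le|\nabla\phi|^2$.

{\rm(ii)} Suppose that $s_0<0$ and that, for some $x\in\Sigma$ and $0\le\zeta<1$,
\[
\phi(y,-\tau)=(1-\zeta)\xi+f(\log\tau),\qquad\text{where }\xi=\frac{|y-x|^2}{8\tau}.
\]
Then at $z_0$ one has $f''\ge\zeta\big[f'-(1-\zeta^2)\xi\big]$.
\end{lem}

For $x\in\Sigma$ and $0<\tau\le e$, define
\[
H(x,\tau)=\max_{|y|\le9}\Big[\varphi(y,-\tau)-\frac{|y-x|^2}{8\tau}\Big].
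\]

\begin{lem}\label{conv}
Let $x\in\Sigma$.

{\rm(i)} $H(x,\tau)$ is a finite convex function of $\log\tau$. For $\tau\le1$, its right derivative $\nu(x,\tau)$ with respect to $\log\tau$ lies in $[0,2]$, and $H(x,\tau)\ge-2+2\log\tau$.

{\rm(ii)} If $\tau\le1/2$, $|y|\le9$ and $\xi=|y-x|^2/(8\tau)$, then
\begin{equation}\label{far}
\varphi(y,-\tau)-\xi\le H(x,\tau)+\nu(x,2\tau)-\xi/3 .
\end{equation}

{\rm(iii)} Let $r\le1/2$ and $\theta\ge100r^2$, and suppose that $\nu(x,100r^2/\theta)\le\theta/20$. Then, for large $k$, the triple $(x,r,\theta N_k)$ is admissible for $u_k$, and $M(x,r,\theta N_k)\ge e^{-CN_k}$. The constant $C$ depends only on $r$ and $\theta$.
\end{lem}

\begin{proof}
\emph{Step 1.} We claim that, for $\tau\le e$, $|y|\le9$ and $-\tau\le s\le0$,
\begin{equation}\label{HL}
\varphi(y,s)\le\max\{H(x,\tau),-8/\tau\}+\frac{|y-x|^2}{4(\tau-s)} .
\end{equation}
This holds for $s=-\tau$ by definition. It holds for $|y|=9$ because $\varphi\le0$ and $|y-x|\ge8$. The right side solves $\partial_s\phi=|\nabla\phi|^2$. Suppose that \eqref{HL} fails somewhere, and add $\eps(s+\tau)$ to its right side, with $\eps>0$ small. The left side minus the right side then has a positive maximum at a point with $|y|<9$ and $s>-\tau$. This contradicts Lemma \ref{visc}(i).

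\emph{Step 2.} Put $g(\ell)=H(x,e^\ell)$ for $\ell\le1$. This function is upper semicontinuous and nonpositive. By \eqref{nontriv} and \eqref{HL}, $\max\{g(\ell),-8e^{-\ell}\}\ge-2$ on $[0,1]$. Since $8/e>2$, we get $g\ge-2$ on $[0,1]$.

If $g(\ell)>-8e^{-\ell}$, the maximum defining $H$ is attained in $|y|<9$. By Lemma \ref{visc}(ii) with $\zeta=0$, such an $\ell$ cannot be an interior local maximum of $g-f$ when $f''<0$.

Let $f_0(\ell)=3(\ell-1)$. Then $f_0(\ell)>-8e^{-\ell}$, $g(0)>f_0(0)$ and $g(1)\le f_0(1)$. Suppose that $g(\ell_0)\le f_0(\ell_0)$ for some $\ell_0<0$. Put $f=f_0+\eps(\ell-\ell_0)(1-\ell)$ with $\eps>0$ small. Then $g-f$ has a positive maximum in $(\ell_0,1)$, which we have just excluded. Thus $g(\ell)>-8e^{-\ell}$ for all $\ell\le1$.

The same perturbation now shows that, on any compact interval, $g$ minus an affine function attains its maximum at an endpoint. So $g$ is convex. It is nondecreasing because it is bounded above near $-\infty$. Its right derivative on $(-\infty,0]$ is at most $g(1)-g(0)\le2$. This proves (i), and shows that the term $-8/\tau$ may be dropped in \eqref{HL}.

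\emph{Step 3.} Use \eqref{HL} with $2\tau$ in place of $\tau$ and with $s=-\tau$. Since $H(x,2\tau)\le H(x,\tau)+\nu(x,2\tau)$, we obtain (ii).

For (iii), put $\tau'=100r^2/\theta$ and $\tau=\tau'/200$. By \eqref{HL},
\[
\varphi\le H(x,\tau')+\theta/4\qquad\text{on }\overline B(x,10r)\times[-\tau',0].
\]
Let $y$ attain the maximum in $H(x,\tau)$. By \eqref{far}, $|y-x|^2\le24\tau\theta/20<r^2$. Hence $(y,-\tau)\in B(x,r)\times(-r^2/\theta,0)$. Moreover,
\[
\varphi(y,-\tau)\ge H(x,\tau)\ge H(x,\tau')-\frac\theta{20}\log200\ge H(x,\tau')-\frac\theta2 .
\]
As $\theta/4+\theta/2<\theta$, (iii) follows from \eqref{relax} and the lower bound in (i).
\end{proof}

\emph{The second step is to show that $\nu$ is small outside a set of codimension almost one.}

\begin{lem}\label{count}
Let $\Sigma=\overline B_1$, $0<\eta\le2$ and $\delta>0$. For $0<\rho\le1$, the set $\{x\in\overline B_1:\nu(x,\rho^2)\ge\eta\}$ is covered by at most $C\rho^{1-n-\delta}$ sets of diameter at most $\rho$. The constant $C$ depends only on $n,\eta,\delta$.
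\end{lem}

\begin{proof}
\emph{Step 1.} Let $0<\omega<1$. We claim that there are $L>1$ and $\eps>0$, depending only on $\eta$ and $\omega$, with the following property. Suppose that $Y\subset\overline B_1$ has diameter at most $\rho$, that $L\rho^2\le1/2$, and that for some $\nu_0\in[\eta,2]$
\begin{equation}\label{pinch}
\nu_0\le\nu(x,\tau)\le\nu_0+\eps\qquad\text{for }x\in Y,\quad\rho^2\le\tau\le L\rho^2 .
\end{equation}
Then for each $x\in Y$ there is a unit vector $\mathbf e$ such that
\begin{equation}\label{half}
\mathbf e\cdot(x'-x)\le\omega\rho\qquad\text{for all }x'\in Y.
\end{equation}

Let $x,x'\in Y$. By \eqref{far}, a point $y$ attaining $H(x',L\rho^2)$ satisfies $|y-x'|\le7\sqrt L\rho$. Using this point in the definition of $H(x,L\rho^2)$ gives $H(x',L\rho^2)\le H(x,L\rho^2)+2/\sqrt L$. By \eqref{pinch},
\begin{equation}\label{compare}
H(x',\tau)\le H(x,\tau)+2/\sqrt L+\eps\log L\qquad\text{for }\rho^2\le\tau\le L\rho^2 .
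\end{equation}

Next we find a point which almost attains $H(x,\tau)$ and is far from $x$. Take parameters with $e\le L_0\le L/e$, $0<\zeta\le1/10$ and $\eps<\zeta\eta/8$. Put $\tau_0=L_0\rho^2$, $\ell=\log(\tau/\tau_0)$ and $\xi=|y-x|^2/(8\tau)$. Let $(y,\tau)$ maximize
\[
\varphi(y,-\tau)-(1-\zeta)\xi-\nu_0\ell-\zeta\nu_0\ell^2/4\qquad\text{over }|y|\le9,\ |\ell|\le1 .
\]
The maximum is at least $H(x,\tau_0)$. By \eqref{pinch}, $H(x,\tau_0)\ge H(x,\tau)-\nu_0\ell-\eps$. Therefore
\begin{equation}\label{near}
\varphi(y,-\tau)-\xi\ge H(x,\tau)-\zeta\xi+\zeta\nu_0\ell^2/4-\eps .
\end{equation}
Together with \eqref{far}, this gives $\xi\le10$.

Suppose that $\xi<\nu_0/8$. Then $|y|<9$. The left side of \eqref{near} is at most $H(x,\tau)$, so also $|\ell|<1$. Lemma \ref{visc}(ii) then gives
\[
\frac{\nu_0}2\ge\nu_0+\frac{\zeta\nu_0\ell}2-\xi\ge\Big(1-\frac1{20}-\frac18\Big)\nu_0,
\]
which is false. Hence $\xi\ge\nu_0/8$, and so $|y-x|^2\ge\eta\tau$.

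For $x'\in Y$ we have $\varphi(y,-\tau)\le H(x',\tau)+|y-x'|^2/(8\tau)$. By \eqref{compare} and \eqref{near},
\[
|y-x|^2-|y-x'|^2\le8\tau E,\qquad E=10\zeta+\eps+2/\sqrt L+\eps\log L .
\]
With $\mathbf e=(y-x)/|y-x|$, it follows that
\[
\mathbf e\cdot(x'-x)\le\frac{\rho^2+8\tau E}{2\sqrt{\eta\tau}}\le\frac{C}{\sqrt\eta}\big(L_0^{-1/2}+EL_0^{1/2}\big)\rho .
\]
Choose, in this order, $L_0$ large, $\zeta$ small, $L$ large and $\eps$ small. This proves \eqref{half}.

\emph{Step 2.} By \eqref{half}, every point of $Y$ is within $2\omega\rho$ of the boundary of the convex hull of $Y$. The $3\omega\rho$-neighbourhood of this boundary has volume at most $C_n\omega\rho^n$. After enlarging $C_n$, we conclude that $Y$ is a union of at most $C_n\omega^{1-n}$ sets of diameter at most $\omega\rho$. Fix $\omega$ so small that $C_n\le\omega^{-\delta/2}$.

\emph{Step 3.} Since $\nu$ is nondecreasing in $\tau$, it suffices to treat $\rho=\omega^J$ with $J\in\mathbb N$. To each $x$ in the set under consideration, attach the sequence
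\[
k_j=\lfloor\nu(x,\omega^{2j})/\eps\rfloor,\qquad0\le j\le J.
\]
It is nonincreasing with values in $[0,2/\eps]$. There are at most $(J+2)^{1+2/\eps}$ such sequences. Fix one of them, and let $Z$ be the set of points to which it is attached.

Choose $j_0$ with $\omega^{-2j_0}\ge2L$. Call $j$ regular if $j\ge j_0$ and $k_{j-j_0}=k_j$. All but at most $j_0(1+2/\eps)$ indices are regular. If $j$ is regular, every subset of $Z$ of diameter at most $\omega^j$ satisfies \eqref{pinch} with $\rho=\omega^j$ and $\nu_0=\max\{\eta,\eps k_j\}$. By Step 2, it splits into at most $\omega^{1-n-\delta/2}$ sets of diameter at most $\omega^{j+1}$. At the other indices we split trivially into $C\omega^{-n}$ sets. So $Z$ is covered by $C\rho^{1-n-\delta/2}$ sets of diameter at most $\rho$. Finally, $(J+2)^{1+2/\eps}\le C\rho^{-\delta/2}$.
\end{proof}

\emph{The third step is a covering lemma for solutions.} From now on, $d$ and $\gamma$ are as in Proposition \ref{P1}, and $\delta=d-n+1$.

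\begin{lem}\label{step}
There are $\eps>0$ and $p,N_0,C\ge1$ with the following property. Let $N\ge N_0$, and let $u$ be an $\eps$-solution in $Q(0,10,N)$, without boundary, for which $(0,1,N)$ is admissible. Then there is a finite, possibly empty, family of admissible triples $(x_i,r_i,N_i)$, with $x_i\in\overline B_1$, $1/C\le r_i\le1/2$ and $N_i\ge N_0$, such that
\begin{gather}
\sum_iN_i^pr_i^d\le\tfrac12N^p,\qquad N_i^pr_i^\gamma\le N^p,\label{s1}\\
M(x_i,r_i,N_i)\ge e^{-CN}M(0,1,N),\label{s2}\\
|u(x,t)|\ge e^{-CN}M(0,1,N)\quad\text{for }x\in B_1\setminus\bigcup_iB(x_i,r_i),\ \ -1/C\le t\le0 .\label{s3}
\end{gather}
\end{lem}

\begin{proof}
\emph{Step 1: large $N$.} Put $\theta=40^{-1/\gamma}$. For small $r$, define $p\ge1$ by $40^p=r^{-\gamma}$, so that $\theta^p=r$. Let $\{x_i\}$ be a maximal $r/2$-separated subset of $\overline B_1$. Its cardinality is comparable to $r^{-n}$, and the balls $B(x_i,r)$ cover $\overline B_1$.

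Given a profile, put $\theta_i=\theta$ if $\nu(x_i,100r^2/\theta)\le\theta/20$, and $\theta_i=40$ otherwise. By Lemma \ref{count}, there are at most $Cr^{1-n-\delta/2}$ indices of the second kind, with $C$ independent of $r$ and of the profile. Hence
\[
\sum_i\theta_i^pr^d\le Cr^\delta+Cr^{\delta/2-\gamma},\qquad\theta_i^pr^\gamma\le1 .
\]
Fix $r$ so small that this sum is at most $1/2$ and that at least one index is of the first kind. This also fixes $p$. Since $\nu\le2$, Lemma \ref{conv}(iii) applies to every $(x_i,r,\theta_i)$. For an index of the first kind, it applies to $(x_i,r,1)$ as well.

It follows that there are $\eps>0$ and $N_0\ge1$ such that the following two statements hold whenever $N\ge N_0$ and $u$ is as in the lemma.
\begin{itemize}
\item[(a)] There are $\theta_i\in\{\theta,40\}$ for which the triples $(x_i,r,\theta_iN)$ are admissible and satisfy \eqref{s1} and \eqref{s2}.
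\item[(b)] For some $i$, the triple $(x_i,r,N)$ is admissible and satisfies \eqref{s2}.
\end{itemize}
Indeed, a sequence of counterexamples with $\eps\to0$ and $N\to\infty$ would generate a profile contradicting the previous paragraph. Condition \eqref{s3} is void for the family in (a). This proves the lemma for $N\ge N_0/\theta$.

\emph{Step 2: $N_0\le N\le N_0/\theta$.} Keep $p$ and $N_0$ fixed, and suppose that no $\eps$ and $C$ work in this range. Then the conclusion fails with $C=k$ for some $(1/k)$-solution $u_k$, whose parameter we denote by $N^{(k)}$. Normalize so that $M(0,10,N^{(k)})=1$. Along a subsequence, $N^{(k)}\to N$ and $u_k\to v$ uniformly on compact subsets of $Q(0,10,N)$. The limit $v$ solves the heat equation, and $(0,1,N)$ is admissible for $v$. The function $v$ is smooth up to $t=0$, and $g=v(\cdot,0)$ is real analytic in $B_{10}$.

We claim that $g\not\equiv0$. Apply (b) repeatedly to $v$, rescaling each time. We obtain points $x^j$ with $|x^{j+1}-x^j|\le r^j$ and
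\[
\sup_{Q(x^j,r^j,N)}|v|\ge e^{-CN(j+1)} .
\]
So $v$ does not vanish to infinite order at $(\lim x^j,0)$. Since $\partial_t^i\partial_x^\alpha v(\cdot,0)=\Delta^i\partial^\alpha g$, the claim follows.

By analyticity and compactness, there are $l\in\mathbb N$ and $c>0$ such that
\[
W(x,\rho):=\sum_{|\alpha|\le l}|\partial^\alpha g(x)|\rho^{|\alpha|}\ge c\rho^l\qquad\text{for }x\in\overline B_1,\ \rho\le1 .
\]
Expand $v$ at $(x,0)$ up to parabolic degree $l$; the remainder on $Q(x,10\rho,1)$ is $O(\rho^{l+1})$. For small $\rho$ and uniformly in $x\in\overline B_1$, we get
\[
\sup_{Q(x,10\rho,1)}|v|\le CW(x,\rho),\qquad\sup_{B(x,\rho)}|g|\ge W(x,\rho)/C .
\]
Thus there is $N'\ge N_0/\theta$ such that $(x,\rho,N')$ is admissible for $v$, with strict inequality, for all $x\in\overline B_1$ and all small $\rho$.

The zero set of $g$ has dimension at most $n-1<d$. Its part in $\overline B_1$ can therefore be covered by finitely many such balls $B(x_i,r_i)$, with $\sum r_i^d$ as small as we wish. In particular, we can arrange \eqref{s1} with $N_i=N'$. On the compact set $\overline B_1\setminus\bigcup B(x_i,r_i)$, the function $|v(\cdot,t)|$ is bounded below for $t$ near $0$. By uniform convergence, this family has all the required properties for $u_k$ when $k$ is large, with a constant independent of $k$. This is a contradiction.
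\end{proof}

\emph{The fourth step is to iterate the covering.}

\begin{lem}\label{local}
Let $u$ and $N$ be as in Lemma \ref{step}. Then conclusions {\rm(i)} and {\rm(ii)} of Proposition \ref{P1} hold with $K$ replaced by $B_1$, $t_2$ by $0$, and $\|u(t_2)\|$ by $M=M(0,1,N)$.
\end{lem}

\begin{proof}
Apply Lemma \ref{step} repeatedly, rescaling each time. This produces a tree of admissible triples $(x_\alpha,r_\alpha,N_\alpha)$ with root $(0,1,N)$. Write $|\alpha|$ for the generation of the node $\alpha$. By \eqref{s1},
\begin{equation}\label{tree}
\sum_{|\alpha|=j}N_\alpha^pr_\alpha^d\le2^{-j}N^p,\qquad1\le N_\alpha\le Nr_\alpha^{-\gamma/p}.
\end{equation}
Given $x\in B_1$, start at the root and pass to a child whose ball contains $x$, for as long as there is one. If this chain $\alpha_0,\alpha_1,\dots$ stops at $\alpha_j$, then \eqref{s2} and \eqref{s3} give
\begin{equation}\label{chain}
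|u(x,t)|\ge M\exp\Big(-C\sum_{i\le j}N_{\alpha_i}\Big)\qquad\text{for }-r_{\alpha_j}^2/C\le t\le0 .
\end{equation}

(i) Let $g_j(x)$ be the largest $N_\alpha$ with $|\alpha|=j$ and $x\in B(x_\alpha,r_\alpha)$, or $0$ if there is none. By \eqref{tree}, $\int g_j^p\,d\sigma\le\Gamma2^{-j}N^p$. Hence $\int\sum_jg_j\,d\sigma\le C\Gamma^{1/p}N$. In particular, the chain stops for $\sigma$-almost every $x$. By \eqref{chain},
\[
\int\log|u(x,0)|\,d\sigma\ge\log M-C\Gamma^{1/p}N .
\]
Jensen's inequality gives (i).

(ii) Let $X$ be the union of the balls $B(x_\alpha,\rho)$ over the nodes with $\rho/C\le r_\alpha<\rho$, where $C$ is the constant of Lemma \ref{step}. By \eqref{tree}, there are at most $2N^p(C/\rho)^d$ such nodes. If $x\notin X$, all radii in its chain are at least $\rho$, so the chain stops. These radii decrease at least geometrically. By \eqref{tree}, the sum in \eqref{chain} is at most $CN\rho^{-\gamma/p}$.
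\end{proof}

\emph{The last step is to pass to the whole domain.} Let $u$, $t_1$, $t_2$, $N$ be as in Proposition \ref{P1}, and normalize $\|u(t_2)\|=1$. By \eqref{energy} and \eqref{loc},
\begin{equation}\label{upper}
|u|\le e^{CN}\qquad\text{on }\Omega\times[t_2-1/(2N),t_2].
\end{equation}
For $x\in\Omega$ and small $r$, put
\[
u_{x,r}(y,t)=u\big(x+\lambda rA(x,t_2)^{1/2}y,\ t_2+\lambda^2r^2t\big).
\]
Under this change of variables, the image of $B_1$ contains $B(x,r)$, and the image of $B_R$ lies in $B(x,\lambda^2Rr)$. On $Q(0,10,N')$ with $N'\ge N$, the new coefficients satisfy the smallness condition with $\eps=Cr$. From \eqref{upper} we obtain:

\medskip
\noindent$(*)$ \emph{If $|u(\cdot,t_2)|\ge e^{-C_1N}$ at some point of $B(x,r)$, then for $u_{x,r}$ the triple $(0,1,C_2N)$ is admissible and $M(0,1,C_2N)\ge e^{-C_1N}$. Here $C_2$ is any constant which is large enough in terms of $C_1$.}
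\medskip

Since $\|u(t_2)\|=1$, there is $x_1\in\Omega$ with $|u(x_1,t_2)|\ge\frac12|\Omega|^{-1/2}$. This point may be close to $\partial\Omega$. Let $\kappa$ be given by (G) with $L=10\lambda^2$, and put $\kappa'=\kappa/\lambda^2$. Consider solutions with boundary for which $U$ is star-shaped with respect to $B_{\kappa'}$. By Lemma \ref{conv}(iii) with $\Sigma=\{0\}$ and $\theta=40$, and by contradiction as before, there is $\eps'>0$ with the following property. If $N'$ is large and $(0,1,N')$ is admissible for such an $\eps'$-solution, then $(0,\kappa'/10,40N')$ is admissible and
\[
M(0,\kappa'/10,40N')\ge e^{-CN'}M(0,1,N').
\]
Fix a small $r$, depending only on the data, $d$ and $\gamma$, and let $x$ be given by (G). By $(*)$, the preceding statement applies to $u_{x,r}$ with $N'=C_2N$. The cylinder $Q(0,\kappa',40N')$ does not meet the boundary. So we may rescale and apply Lemma \ref{local}(i), with normalized Lebesgue measure. We find a point $x_2\in\Omega$ such that
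\[
\operatorname{dist}(x_2,\partial\Omega)\ge c,\qquad|u(x_2,t_2)|\ge e^{-CN},
\]
where $c>0$ does not depend on $u$.

Let $K'\subset\Omega$ be a compact connected set containing $K$ and all points of $\Omega$ at distance at least $c$ from $\partial\Omega$. Now fix $r$ so small that, for every $x\in K'$, $u_{x,r}$ is an $\eps$-solution without boundary, with $\eps$ as in Lemma \ref{step}. Cover $K'$ by finitely many balls $B(x^i,r/4)$ with $x^i\in K'$.

Suppose that $B(x^i,r/4)$ contains a point where $|u(\cdot,t_2)|\ge e^{-CN}$. By $(*)$, Lemma \ref{local} applies to $u_{x^i,r}$. Any ball of the cover which meets $B(x^i,r/4)$ lies in $B(x^i,r)$. By Lemma \ref{local}(i), applied to normalized Lebesgue measure on that ball, it also contains such a point, with a larger $C$. Starting from $x_2$ and using connectedness, we reach every ball of the cover in a bounded number of steps.

Thus Lemma \ref{local} applies to every $u_{x^i,r}$, with parameter $CN$ and with $M\ge e^{-CN}$. Taking the union of the exceptional sets gives Proposition \ref{P1}(ii). Restricting $\sigma$ to a ball of the cover with the largest measure gives Proposition \ref{P1}(i). \qed

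\section{Applications to bang-bang controls}

Let $D\subset\Omega\times(0,T)$ be measurable with $|D|>0$, and let $y^0\in L^2(\Omega)$. With coefficients as in Section 1, consider
\begin{equation}\label{ctrl}
\left\{\begin{array}{ll}
\partial_ty-\dv(A\nabla y+by)+ay=1_Df&\text{in }\Omega\times(0,T),\\
y=0&\text{on }\partial\Omega\times(0,T),\\
y(\cdot,0)=y^0.&
\end{array}\right.
\end{equation}
We call $f\in L^\infty(D)$ a \emph{null control} if $y(\cdot,T)=0$. After time reversal, the adjoint equation has the form \eqref{eq}. So its solutions $\psi$ satisfy $\|\psi(0)\|\le C\|\psi\|_{L^1(D)}$, by Theorem \ref{T1}. Apply the Hahn--Banach theorem in $L^1(D)$ to the functional $\psi|_D\mapsto-\int_\Omega y^0\psi(x,0)\,dx$. This gives a null control with
\begin{equation}\label{cost}
\|f\|_{L^\infty(D)}\le C\|y^0\|_{L^2(\Omega)} .
\end{equation}
The same holds on any time subinterval, with any control set of positive measure. The perturbation arguments below are those of \cite{PW} and \cite{AEWZ}. For the equation \eqref{ctrl}, they now give the bang-bang property at almost every point of space-time.

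\subsection{Norm optimal bang-bang control}

\begin{thm}
There is exactly one null control $f^*$ of least norm in $L^\infty(D)$. It satisfies $|f^*|=\|f^*\|_{L^\infty(D)}$ almost everywhere in $D$.
\end{thm}

\begin{proof}
Existence follows from \eqref{cost} and weak-$*$ compactness. Let $M$ be the least norm; we may assume $M>0$. Suppose that a minimizer $f$ satisfies $|f|\le M-\eps$ on a set $D'\subset D$ of positive measure. Let $g$ be a null control supported in $D'$. For small $s>0$, $(1-s)f+sg$ is a null control of norm less than $M$, which is absurd. So every minimizer has modulus $M$ almost everywhere. The mean of two minimizers is a minimizer, hence the two coincide.
\end{proof}

\subsection{Time optimal bang-bang control}

Fix $M>0$ and put $D_\tau=D\cap\{t>\tau\}$. Let $\mathcal P$ be the set of pairs $(\tau,f)$ such that $0\le\tau<T$ and $f$ is a null control which vanishes outside $D_\tau$ and satisfies $|f|\le M$.

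\begin{thm}
If $(\tau^*,f^*)\in\mathcal P$ maximizes $\tau$ over $\mathcal P$, then $|f^*|=M$ almost everywhere in $D_{\tau^*}$. There is at most one such pair.
\end{thm}

\begin{proof}
Otherwise there are $\tau_1>\tau^*$, $\eps>0$ and a set $D'\subset D_{\tau_1}$ of positive measure on which $|f^*|\le M-\eps$. Let $\tau^*<\tau<\tau_1$. Switching off $f^*$ during $(\tau^*,\tau)$ changes $y(\cdot,\tau_1)$ by $O(\tau-\tau^*)$ in $L^2(\Omega)$. By \eqref{cost} on $(\tau_1,T)$, a control $g$ supported in $D'$, with $|g|\le C(\tau-\tau^*)$, cancels the effect of this change at time $T$. For $\tau$ close to $\tau^*$ we get $(\tau,1_{D_\tau}f^*+g)\in\mathcal P$, contradicting maximality. Uniqueness follows by taking means.
\end{proof}

\section*{Appendix}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

\subsection*{Proof of Proposition \ref{P2}}

Put $t_0=T$, and choose $t_k$ with $m((0,t_k))=2^{-k}$. Write $F_k=F(t_k)$, so that $0=F_0\le F_k\le F(0)$. Fix $k$ and take
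\[
N=C_2\,2^{k/\beta}(1+F_{k+2})^{1/(1+\beta)},
\]
with $C_2$ large in terms of $\Gamma$ and $\beta$. Then $1/N\le2^{-k-2}$. Also $1/N\le t_{k+1}-t_{k+2}$, because this gap is at least $(2^{-k-2}/\Gamma)^{1/\beta}$. Fubini's theorem for $m$ and the Stieltjes measure $-dF$ gives
\[
\int_{[t_{k+1},t_k]}\big(F(t-1/N)-F(t)\big)\,dm(t)\le\Gamma N^{-\beta}F_{k+2}\le2^{-k-2}N .
\]
By Chebyshev's inequality, the compact set $G=\{t\in[t_{k+1},t_k]:F(t-1/N)-F(t)\le N\}$ has $m(G)\ge2^{-k-2}$. So \eqref{hyp} yields
\[
F_k\le J+C^{k+1}(1+F_{k+2})^{\alpha/(1+\beta)} .
\]
Since $\alpha<1+\beta$, Young's inequality provides $L>1$ such that, for every $\eps>0$,
\[
F_k\le J+\eps F_{k+2}+C_\eps L^k .
\]
Take $\eps=1/(2L^2)$ and iterate over even $k$. As $(F_k)$ is bounded, we get $0=F_0\le J/(1-\eps)+2C_\eps$. \qed

\subsection*{Proof of Lemma \ref{visc}}

We drop the index $k$, and put $U=B_{10}$ when there is no boundary. The function $v$ satisfies
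\[
h\partial_sv-h^2\dv(A\nabla v)=-h^2(b\cdot\nabla v+av),
\]
and $A\to I$ in $W^{1,\infty}(\mathcal Q)$. Suppose that (i) or (ii) fails. Adding a constant and $|z-z_0|^4$ to $\phi$, we may assume that $\varphi-\phi$ has a strict local maximum at $z_0$, equal to $0$. This does not change the first and second derivatives of $\phi$ at $z_0$.

Let $O$ be a small neighbourhood of $z_0$ in $\mathcal Q$. Let $\chi$ be a smooth cutoff supported in $O$ and equal to $1$ near $z_0$. Put
\begin{gather*}
w=\chi e^{-\phi/h}v,\qquad V=\partial_s\phi-A\nabla\phi\cdot\nabla\phi,\qquad X=2A\nabla\phi,\\
\mathcal Sw=-h^2\dv(A\nabla w)+Vw,\qquad\mathcal Dw=h(\partial_sw-X\cdot\nabla w).
\end{gather*}
Norms and scalar products are those of $L^2(dyds)$, and $\|w\|_h^2=\|w\|^2+\|h\nabla w\|^2$.

\emph{Step 1: reduction to a Carleman inequality.} A direct computation gives $\mathcal Sw+\mathcal Dw=R_1+R_2$, where
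\[
R_1=h\dv(A\nabla\phi)w-h^2b\cdot\nabla w-h(b\cdot\nabla\phi)w-h^2aw .
\]
The term $R_2$ is supported in the support of $\nabla_{y,s}\chi$, and $|R_2|\le Ce^{-\phi/h}(|v|+|h\nabla v|)$. By the assumption on $q$ and Sobolev's inequality, $\|aw\|\le C(\|w\|+\|\nabla w\|)$. Hence $\|R_1\|\le Ch\|w\|_h$.

Near the support of $\nabla_{y,s}\chi$, the function $\varphi-\phi$ is bounded above by a negative constant. We use \eqref{relax}, and then \eqref{loc} for $u$ with $r=h$. In the variables $(y,s)$, the cylinders in \eqref{loc} then have size $h$, so $e^{\phi/h}$ varies on them by a bounded factor. This gives $\|R_2\|\le e^{-c/h}$ for some $c>0$.

We show below that, for $O$ small and $k$ large,
\begin{equation}\label{carl}
h\|w\|_h^2\le C\|\mathcal Sw+\mathcal Dw\|^2 .
\end{equation}
Then $R_1$ can be absorbed, and $\|w\|\le e^{-c/(2h)}$. By \eqref{loc} again, $h\log|v|\le\phi-c/3$ in a fixed neighbourhood of $z_0$. By \eqref{relax}, this contradicts $\varphi(z_0)=\phi(z_0)$.

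\emph{Step 2: the case where {\rm(i)} fails.} Then $V$ is bounded below on $O$ by a positive constant. Hence $\langle\mathcal Sw,w\rangle\ge\|w\|_h^2/C$. Moreover $\langle\mathcal Dw,w\rangle\ge-Ch\|w\|^2$, since the term at $s=0$ is nonnegative. These two inequalities imply \eqref{carl}.

\emph{Step 3: the case where {\rm(ii)} fails.} We take $O$ away from $s=0$. The function $w$ solves a Dirichlet problem for $\partial_s-h\dv(A\nabla)$ with zero initial value and right side in $L^2$. For symmetric coercive forms which are Lipschitz in time, such solutions satisfy $\partial_sw\in L^2$ \cite{ADLO}. So $g=-\dv(A\nabla w)$ is in $L^2$ as well.

Let $o(1)$ denote quantities which are as small as we wish when $O$ is small and $k$ is large. At $z_0$ we have $D_y^2\phi=\Lambda I$ and $\nabla\phi=\Lambda(y_0-x)$, where $\Lambda=(1-\zeta)/(4|s_0|)>0$. Thus, on $O$,
\[
X=2\Lambda(y-x)+o(1),\qquad D_yX=2\Lambda I+o(1).
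\]
We estimate the three parts of $\langle\mathcal Sw,\mathcal Dw\rangle$. First, integration by parts gives
\begin{equation}\label{c1}
2\langle Vw,\mathcal Dw\rangle=h\int\big(-\partial_sV+X\cdot\nabla V+2n\Lambda V+o(1)\big)w^2 .
\end{equation}
Second, by the symmetry of $A$,
\[
\langle g,w(\cdot,\cdot+\eps)-w(\cdot,\cdot-\eps)\rangle=\int\big(A(y,s)-A(y,s+\eps)\big)\nabla w(y,s)\cdot\nabla w(y,s+\eps).
\]
Dividing by $\eps$ and letting $\eps\to0$, we get
\begin{equation}\label{c2}
|\langle g,\partial_sw\rangle|\le o(1)\|\nabla w\|^2 .
\end{equation}

Third, we prove a Rellich inequality by a one-sided variation of the domain. Fix $s$, and put $\mathcal E(w)=\int A\nabla w\cdot\nabla w\,dy$. Let $0\le\widetilde\chi\le1$ be a cutoff supported in $O$ and equal to $1$ near the support of $\chi$. For small $\eps>0$, the map $\Phi(y)=y+\eps\widetilde\chi X(y,s)$ is a bi-Lipschitz homeomorphism of $B_{10}$.

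We claim that $\Phi^{-1}(U)\subset U$. This is clear if $U=B_{10}$. Otherwise $x=0$, and on $O$ we can write $X=2\Lambda(y-y')$ with $y'=y'(y,s)\in B_\kappa$. Then $y$ lies on the segment from $y'$ to $\Phi(y)$, and the claim follows from star-shapedness.

Consequently $w\circ\Phi\in H_0^1(U)$. Convexity of $\mathcal E$ gives the first inequality below, and a change of variables gives the second:
\[
2\int g\,(w\circ\Phi-w)\,dy\le\mathcal E(w\circ\Phi)-\mathcal E(w)\le\Big(\eps\big((4-2n)\Lambda+o(1)\big)+O(\eps^2)\Big)\mathcal E(w).
\]
Divide by $\eps$, let $\eps\to0$, and integrate in $s$. We obtain
\begin{equation}\label{c3}
-2\langle g,X\cdot\nabla w\rangle\ge\big((2n-4)\Lambda-o(1)\big)\int A\nabla w\cdot\nabla w .
\end{equation}

Combining \eqref{c1}, \eqref{c2} and \eqref{c3}, we find
\[
\frac2h\langle\mathcal Sw,\mathcal Dw\rangle\ge\int\big(-\partial_sV+X\cdot\nabla V+4\Lambda V\big)w^2+(2n-4)\Lambda\langle\mathcal Sw,w\rangle-o(1)\|w\|_h^2 .
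\]
The coefficient of $w^2$ is $-\mathcal B+o(1)$, where, with all terms evaluated at $z_0$,
\[
\mathcal B=\partial_s^2\phi-4\nabla\phi\cdot\nabla\partial_s\phi+8\Lambda|\nabla\phi|^2-4\Lambda\partial_s\phi
=\frac1{s_0^2}\Big(f''-\zeta\big[f'-(1-\zeta^2)\xi\big]\Big).
\]
Since (ii) fails, $\mathcal B<0$. Therefore
\[
\|\mathcal Sw+\mathcal Dw\|^2\ge\|\mathcal Sw\|^2+h\Big(|\mathcal B|\,\|w\|^2-C\|\mathcal Sw\|\,\|w\|-o(1)\|w\|_h^2\Big).
\]
Finally, $\|w\|_h^2\le C(\|w\|^2+\|\mathcal Sw\|^2)$, with $C$ independent of the size of $O$. This proves \eqref{carl}. \qed

\subsection*{Proof of (G)}

Suppose that $\Omega$ is convex, with diameter $R$, and that $B(x_*,r_*)\subset\Omega$. Take $x=x_1+(r/R)(x_*-x_1)$ and $\kappa=r_*/R$. Then the convex set $\Omega\cap B(x,Lr)$ contains $B(x,\kappa r)$.

Suppose now that $\Omega$ is of class $C^1$, and take $\kappa=1/8$. If $B(x_1,Lr)\subset\Omega$, let $x=x_1$. Otherwise, for small $r$ and in suitable coordinates, $\Omega$ coincides in $B(x_1,2Lr)$ with $\{\psi>0\}$, where $\psi(y)=y_n-g(y_1,\dots,y_{n-1})$ and $\operatorname{Lip}(g)\le1/(20L)$. Let $x=x_1+(0,\dots,0,r/2)$. Then $\psi\ge r/4$ on $B(x,r/8)$. For $y^0\in B(x,r/8)$, $y^1\in\Omega\cap B(x,Lr)$ and $0\le s\le1$,
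\[
\psi\big((1-s)y^0+sy^1\big)\ge(1-s)\psi(y^0)+s\psi(y^1)-(1-s)r/5>0 .
\]
So the segment from $y^0$ to $y^1$ lies in $\Omega$. \qed

\begin{thebibliography}{GLMO}

\bibitem[AEWZ]{AEWZ} Apraiz, J., Escauriaza, L., Wang, G., Zhang, C.: Observability inequalities and measurable sets, J. Eur. Math. Soc. \textbf{16}, 2433--2475 (2014)

\bibitem[ADLO]{ADLO} Arendt, W., Dier, D., Laasri, H., Ouhabaz, E.M.: Maximal regularity for evolution equations governed by non-autonomous forms, Adv. Differential Equations \textbf{19}, 1043--1066 (2014)

\bibitem[BP]{BP} Barles, G., Perthame, B.: Discontinuous solutions of deterministic optimal stopping time problems, RAIRO Mod\'el. Math. Anal. Num\'er. \textbf{21}, 557--579 (1987)

\bibitem[BM]{BM} Burq, N., Moyano, I.: Propagation of smallness and control for heat equations, J. Eur. Math. Soc. \textbf{25}, 1349--1377 (2023)

\bibitem[CN]{CN} Cheeger, J., Naber, A.: Lower bounds on Ricci curvature and quantitative behavior of singular sets, Invent. Math. \textbf{191}, 321--339 (2013)

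\bibitem[EFV]{EFV} Escauriaza, L., Fern\'andez, F.J., Vessella, S.: Doubling properties of caloric functions, Appl. Anal. \textbf{85}, 205--223 (2006)

\bibitem[EMZ]{EMZ} Escauriaza, L., Montaner, S., Zhang, C.: Analyticity of solutions to parabolic evolutions and applications, SIAM J. Math. Anal. \textbf{49}, 4064--4092 (2017)

\bibitem[Fi]{Fi} Filonov, N.: Second-order elliptic equation of divergence form having a compactly supported solution, J. Math. Sci. \textbf{106}, 3078--3086 (2001)

\bibitem[FI]{FI} Fursikov, A.V., Imanuvilov, O.Yu.: Controllability of Evolution Equations, Lecture Notes Series 34, Seoul National University (1996)

\bibitem[GLMO]{GLMO} Green, A.W., Le Balc'h, K., Martin, J., Orsoni, M.-A.: On the dimension of observable sets for the heat equation, arXiv:2407.20954

\bibitem[HKM]{HKM} Hallgren, M., Koirala, R., Ma, Z.: Structure theory of parabolic nodal and singular sets, arXiv:2511.11570

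\bibitem[HWW]{HWW} Huang, S., Wang, G., Wang, M.: Observability inequality, log-type Hausdorff content and heat equations, arXiv:2411.11573

\bibitem[HJ]{HJ} Huang, Y., Jiang, W.: The nodal sets of solutions to parabolic equations, arXiv:2406.05877

\bibitem[LSU]{LSU} Ladyzhenskaya, O.A., Solonnikov, V.A., Ural'tseva, N.N.: Linear and Quasilinear Equations of Parabolic Type, Amer. Math. Soc., Providence (1968)

\bibitem[Lo]{Lo} Logunov, A.: Nodal sets of Laplace eigenfunctions: polynomial upper estimates of the Hausdorff measure, Ann. of Math. \textbf{187}, 221--239 (2018)

\bibitem[LM]{LM} Logunov, A., Malinnikova, E.: Quantitative propagation of smallness for solutions of elliptic equations, Proc. Int. Congress of Mathematicians, Rio de Janeiro 2018, Vol. III, 2391--2411

\bibitem[Ma]{Ma} Mattila, P.: Geometry of Sets and Measures in Euclidean Spaces, Cambridge University Press (1995)

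\bibitem[M]{M} Miller, L.: A direct Lebeau--Robbiano strategy for the observability of heat-like semigroups, Discrete Contin. Dyn. Syst. Ser. B \textbf{14}, 1465--1485 (2010)

\bibitem[PW]{PW} Phung, K.D., Wang, G.: An observability estimate for parabolic equations from a measurable set in time and its applications, J. Eur. Math. Soc. \textbf{15}, 681--703 (2013)

\bibitem[PWZ]{PWZ} Phung, K.D., Wang, L., Zhang, C.: Bang-bang property for time optimal control of semilinear heat equation, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{31}, 477--499 (2014)

\bibitem[P]{P} Poon, C.C.: Unique continuation for parabolic equations, Comm. Partial Differential Equations \textbf{21}, 521--539 (1996)

\bibitem[WZ]{WZ} Wang, M., Zhang, C.: Observability from measurable sets for heat equations with bounded space-time potentials, arXiv:2611.16811

\bibitem[Z]{Z} Zhu, X.: Observability from measurable sets for one-dimensional heat equations with bounded spacetime potentials, arXiv:2610.05704

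\end{thebibliography}
\end{document}
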